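\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\fG}{\mathfrak G}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Values of $p$-adic sigma and zeta functions]{On the transcendence of values of the $p$-adic sigma and Weierstrass zeta functions}
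\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an elliptic curve over $\Qb$ with good ordinary reduction, we prove that $1$ and the values of the $p$-adic Weierstrass zeta function at independent algebraic points are linearly independent over $\Qb$. In the absence of complex multiplication, we prove that the logarithms of the values of the $p$-adic sigma function on a group of rank $r\geq 2$ span a $\Qb$-space of dimension at least $r^2/4$, about half of the largest possible. The same bound follows for $p$-adic heights over $\Q$. Both results extend to abelian varieties, and come from a transcendence theorem in which abelian subvarieties of the reduction take the place of periods.
\end{abstract}

\maketitle

\section{Introduction.}

Fix a prime $p$ and an embedding $\Qb\subset\Qpb$, and let $E$ be an elliptic curve over $\Qb$ with good ordinary reduction. Mazur and Tate \cite{MT2} attached to $E$ a sigma function $\sigma$, which is singled out among the formal analogues of the function of Weierstrass by having $p$-integral coefficients. Blakestad and Grant \cite{BG} later built $\sigma$ universally from its logarithmic derivative $\zeta$, the $p$-adic Weierstrass zeta function. There are versions in genus two in \cite{Bl} and \cite{Bi}.

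These functions matter because of their values at algebraic points. If $E$ is defined over $\Q$, then up to a rational factor and the logarithm of a rational number, $\log_p\sigma(P)$ is the $p$-adic height of $P$ \cite{MST}. The determinant of the height pairing enters the $p$-adic Birch and Swinnerton-Dyer conjecture \cite{MTT}, and Schneider \cite{Sc} conjectured that it never vanishes.

What is in print about these values mostly requires complex multiplication. Bertrand \cite{Ber} showed that on a CM elliptic curve over $\Q$, a rational point of infinite order has non-zero height. Burungale and Disegni \cite{BD} proved generic non-vanishing for CM abelian varieties in anticyclotomic towers. Without complex multiplication, one knows that at least one of the two pairings attached to the eigenlines of Frobenius is non-zero, but even the non-triviality of the canonical one is listed as open in \cite{AKS}.

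The goal of this paper is to prove linear independence theorems for the values of $\zeta$ and $\log_p\sigma$, and for their analogues on ordinary abelian varieties. We show that $\zeta(Q)$ is transcendental for every algebraic point $Q$ of infinite order, and that independent points give values that are linearly independent together with $1$ (Theorem \ref{zeta}). A group of rank $r$ gives $r(r+1)/2$ basic values of $\log_p\sigma$. We show that for $r\geq 2$ and $E$ without complex multiplication, at least $r^2/4$ of them are linearly independent over $\Qb$, even modulo logarithms of algebraic numbers (Theorem \ref{sigma}). For an abelian variety over $\Q$ of dimension $g$ and rank $r$ with no extra endomorphisms, we also find that the height pairing has rank at least $(r-g)/2$, and that no point of infinite order lies in its kernel once $r>g^2$ (Corollary \ref{heights}). We do not prove Schneider's conjecture. An elliptic curve of rank one falls exactly on the boundary of our inequality (see Remark \ref{boundary}).

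To motivate the method, recall that the complex counterpart of $\zeta(Q)$ is the quotient of a period of the third kind by a period of the first kind. Such numbers are governed by the analytic subgroup theorem \cite{Wu}. More generally, Waldschmidt's algebraic subgroup theorem \cite{Wa} becomes stronger with every period that lies in the subspace under study. The $p$-adic exponential has no periods, so we have to find a substitute for them, and to produce it from the integrality of $\sigma$. We do this in two steps.

I) Let $G$ be a semi-abelian variety, and $B$ an abelian subvariety of its reduction, which need not lift. An analytic subgroup of $G$ may extend along the whole tube of $B$. Since $B$ is projective, it then takes few conditions to make a section of a line bundle small on the subgroup (Proposition \ref{count}). The outcome is an inequality like Waldschmidt's, in which $B$ counts for $2\dim B$ periods (Theorem \ref{main}). Counting sections on a formal neighborhood of a projective subvariety is an old device, for which see \cite{Ha} and \cite{Bo}.

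II) The integrality of $\sigma$ forces a certain cohomology class into the unit root subspace (Lemma \ref{unitroot}, a variant of an argument in \cite{Ka}). That subspace is not cut out by an abelian subvariety. But the eigenvalues of Frobenius are algebraic, so this can be repaired by tensoring $G$ with the integers of a number field (Lemma \ref{half}). We then handle the algebraic coefficients in the manner of Roy \cite{Ro}. The count that produces $r^2/4$ is the one familiar from the Golod--Shafarevich inequality.

The results are stated in \S2. Step I is carried out in \S3 and Step II in \S4, and in \S5 we return to heights.

\section{Preliminaries and statements of results}

\subsection{On semi-abelian varieties and their reductions}

We take $\log_pp=0$, and let $\cL\subset\Qpb$ be the $\Qb$-span of $\log_p\Qb^\times$. The letter $K$ denotes a finite extension of $\Q_p$ over which the objects at hand are defined, with integers $\cO$, uniformizer $\varpi$, and residue field $k$.

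Let $G$ be a semi-abelian variety over $\Qb$, with maximal torus $T$ and abelian quotient $\pi:G\to A$. We put
$$w(G)=\dim T+2\dim A,$$
so that $G[N]$ has $N^{w(G)}$ points. We say that $G$ has good (or good ordinary) reduction if $A$ does. Then $G$ has a model $\cG$ over $\cO$ which is an extension of an abelian scheme $\cA$ by a split torus, and homomorphisms extend to these models. The logarithm of $\cG(\overline\Z_p)$ and $\log_p$ on $T$ combine to give a homomorphism $\log:G(\Qpb)\to\Lie G\otimes\Qpb$.

By a \emph{form} on $G$ we mean an invariant $1$-form with coefficients in $\Qpb$, which we also view as a linear form on the Lie algebra. It is \emph{algebraic} if it is defined over $\Qb$.

Let $B$ be an abelian subvariety of $\cG_k$. Its tube $]B[$ is the rigid space of points that reduce into $B$. Inside it lies the quasi-compact \emph{closed tube}, on which the local equations of $B$ have absolute value at most $|\varpi|$. We will use Berthelot's theorem that the de Rham cohomology of $]B[$ is the rigid cohomology $H^*(B)$ of $B$. This is independent of the smooth ambient scheme and functorial in $B$, and it equals the algebraic de Rham cohomology of any smooth proper lift of $B$ (\cite{Be}, \S1). So a form $\xi$ on $G$ has a class $[\xi]\in H^1(B)$.

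\begin{definition}
A form $\xi$ is \emph{null on $B$} if $[\xi]=0$, that is, if $\xi=d\lambda$ for a rigid analytic function $\lambda$ on $]B[$.
\end{definition}

\subsection{On the canonical splitting}

Suppose that $G$ has good ordinary reduction. As $k$ is finite, the extension $\cG_k$ splits up to isogeny, so it contains a unique abelian subvariety $B_G$ that maps onto $\cA_k$. Let $\cB_G$ be the canonical lift of $B_G$ to $\cO$. The formal groups $\hat\cB_G$ and $\hat\cG$ are of multiplicative type, so the inclusion of their special fibres lifts uniquely to a homomorphism
$$\iota:\hat\cB_G\to\hat\cG.$$
Let $U_G\subset\Lie G\otimes\Qpb$ be the image of the tangent map of $\iota$. It is a complement to $\Lie T\otimes\Qpb$, because $\pi\circ\iota$ is an isogeny. By the uniqueness of $\iota$, a homomorphism $G\to G'$ maps $U_G$ into $U_{G'}$, and onto it if the homomorphism is surjective.

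For $Q\in A^\vee(\Qb)$, let $G_Q$ be the corresponding extension of $A$ by $\Gm$. Let $\xi_Q$ be the form on $G_Q$ that vanishes on $U_{G_Q}$ and restricts to the standard form $dz/z$ on $\Gm$.

\begin{definition}
For $P\in A(\Qb)$, choose $\tilde P\in G_Q(\Qb)$ above $P$, and set
$$\delta(P,Q)=\xi_Q(\log\tilde P)\in\Qpb/\cL.$$
\end{definition}

This does not depend on $\tilde P$. It is additive in $P$, and the functoriality of $U_G$ makes it additive in $Q$. We extend $\delta$ to a $\Qb$-bilinear pairing between $A(\Qb)\otimes\Qb$ and $A^\vee(\Qb)\otimes\Qb$.

If $Q$ reduces to $0$, then $\cG_{Q,k}=\cA_k\times\Gm$. In that case uniqueness gives the following criterion.
\begin{equation}\label{criterion}
\text{A splitting $\hat\cA\to\hat\cG_Q$ over $\cO$ that reduces to the obvious one has tangent space $U_{G_Q}$.}
\end{equation}

\subsection{On sigma and zeta}

Whenever we speak of $\sigma$ and $\zeta$, we take $p>3$ and let $E$ be given by $y^2=x^3+a_4x+a_6$, a model over $\Qb\cap\overline\Z_p$ with good ordinary reduction. Put $t=-x/y$ and $\omega=dx/2y$. By \cite{MT2} or \cite{BG}, there are a unique odd series $\sigma\in t+t^3\cO[[t]]$ and a constant $\beta\in\cO$ such that
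$$d\sigma/\sigma=\zeta\,\omega,\qquad d\zeta=(\beta-x)\,\omega.$$
Both $\sigma$ and $\zeta$ converge at the non-zero points of the kernel of reduction. As a series in the formal logarithm $u$ of $E$, $\sigma$ is the classical sigma series times $\exp(\beta u^2/2)$. So $\sigma$ satisfies every classical identity from which this factor cancels. In particular, if we put
$$\Phi(P,Q)=\frac{\sigma(P+Q)}{\sigma(P)\sigma(Q)},$$
then each of
\begin{equation}\label{rational}
\frac{\Phi(P_1+P_2,Q)}{\Phi(P_1,Q)\Phi(P_2,Q)},\qquad \zeta(P+Q)-\zeta(P)-\zeta(Q),\qquad \frac{\sigma(2P)}{\sigma(P)^4}
\end{equation}
is the expansion of the usual rational function, which is defined over $\Qb$.

We identify $E$ with $E^\vee$ by means of the rigidified line bundle $\cP$ on $E\times E$ that has a rational section $s$ with divisor $\{P+Q=O\}-\{P=O\}-\{Q=O\}$. Thus $G_Q$ is the complement of the zero section in $\cP|_{E\times Q}$.

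\begin{lemma}\label{dictionary}
Let $P$ and $Q$ be non-zero algebraic points in the kernel of reduction.

a) The form $\xi_Q-\zeta(Q)\omega$ is algebraic.

b) If $P+Q\neq O$, then $\delta(P,Q)\equiv\log_p\Phi(P,Q)$ modulo $\cL$. In particular, $\delta(P,P)\equiv2\log_p\sigma(P)$.
\end{lemma}

\begin{proof}
The group law gives $s(P_1+P_2,Q)=c\cdot s(P_1,Q)s(P_2,Q)$, where $c$ is a rational function on $E^3$ with the same divisor as the first function in (\ref{rational}). After scaling $s$ by an algebraic constant, these two functions are equal. So $s/\Phi$ is a homomorphism in its first variable.

Along $Q=O$, the section $t(Q)s$ has trivial divisor and $t(Q)\Phi=1$. Hence $s/\Phi$ is constant there, and so is the unit section. Since $\sigma/t$ is a unit in $\cO[[t]]$, it follows that $s/\Phi$ generates $\cP$ on $\hat E\times\hat E$ over $\cO$. Thus for fixed $Q$, it is a splitting as in (\ref{criterion}).

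Write the points of $G_Q$ as $z\cdot s(P,Q)$. Over the kernel of reduction, $z\Phi(P,Q)$ is the homomorphism to $\Gm$ that kills the splitting and is the identity on $\Gm$. Therefore
$$\xi_Q\circ\log=\log_p(z\Phi(P,Q)),\qquad \xi_Q=\frac{dz}{z}+(\zeta(P+Q)-\zeta(P))\,\omega.$$
Both parts now follow from (\ref{rational}), taking $z=1$ for (b).
\end{proof}

\subsection{Statements of results}

\begin{theorem}\label{zeta}
Let $Q_1,\dots,Q_r\in E(\Qb)$ lie in the kernel of reduction and be linearly independent over $\End(E)$. Then $1,\zeta(Q_1),\dots,\zeta(Q_r)$ are linearly independent over $\Qb$.
\end{theorem}

\begin{theorem}\label{sigma}
Suppose that $E$ has no complex multiplication. Let $r\geq2$, and let $P_1,\dots,P_r\in E(\Qb)$ lie in the kernel of reduction and be linearly independent over $\Z$. Then the $r(r+1)/2$ numbers
$$\log_p\sigma(P_i),\qquad \log_p\sigma(P_i+P_j)\quad(i<j)$$
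span a $\Qb$-subspace of $\Qpb/\cL$ of dimension at least $r^2/4$.
\end{theorem}

These are the one-dimensional cases of the next two theorems. In them $p$ is any prime, and $A$ is an abelian variety over $\Qb$ of dimension $g\geq1$ with good ordinary reduction.

\begin{theorem}\label{generalzeta}
Let $C$ be a non-zero abelian subvariety of $A^\vee$, and suppose that the multiples of $(Q_1,\dots,Q_r)\in C(\Qb)^r$ are Zariski dense in $C^r$. Then no non-trivial linear combination of $\xi_{Q_1},\dots,\xi_{Q_r}$ is an algebraic form on $G_{Q_1}\times_A\dots\times_AG_{Q_r}$. In particular, if $Q$ has infinite order, then $U_{G_Q}$ is not defined over $\Qb$.
\end{theorem}

\begin{theorem}\label{generalsigma}
Suppose that $\End(A)=\Z$. Let $P_1,\dots,P_r\in A(\Qb)$ be linearly independent over $\Z$, and likewise $Q_1,\dots,Q_s\in A^\vee(\Qb)$.

a) If a matrix over $\Qpb$ of rank $\rho$ is congruent to $(\delta(P_i,Q_j))$ modulo $\cL$, then
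$$rs\leq g^2+\rho\,(r+s+2g).$$

b) If $r=s\geq2g^2$, then the $\delta(P_i,Q_j)$ span a $\Qb$-space of dimension at least $r^2/(4g^2)$.
\end{theorem}

All four will be deduced from the following theorem, in which the reduction need not be ordinary.

\begin{theorem}\label{main}
Let $G$ be a semi-abelian variety over $\Qb$ with good reduction, $B$ an abelian subvariety of $\cG_k$, and $\Gamma$ a finitely generated subgroup of $G(\Qb)\cap\cG(\overline\Z_p)$. Let $\Omega$ be a $\Qb$-space of algebraic forms. Let $\Xi\neq0$ be a subspace of $\Omega\otimes\Qpb$ whose elements vanish on $\log\Gamma$ and are null on $B$. For each connected algebraic subgroup $H$ of $G$, put
$$m(H)=w(G/H)+\rank\,(\Gamma+H)/H,\qquad e(H)=\dim\{\xi\in\Omega:\xi|_H=0\},$$
and write $m=m(0)$ and $e=e(0)$. Suppose that $m>2e$, and that $m(H)\geq(m/e)\,e(H)$ for all $H$. Then
$$m\dim\Xi\leq e\,(w(G)-2\dim B).$$
\end{theorem}

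\section{The constructions}

In this section we prove Theorem \ref{main}. Put $d=\dim G$, $b=\dim B$, $q=\dim\Xi$, and $w=w(G)$. Let $W\subset\Lie G$ be the common kernel of the forms in $\Omega$. Let $\Theta$ be the fourth power of a symmetric ample line bundle on $A$. All line bundles on $A$ are taken to be rigidified at the origin.

We fix a number field $F$ over which $G$, $\Theta$, $W$, and the points of $\Gamma$ are defined and $T$ splits. We fix $K\supset F$ over which $\Xi$ and $B$ are defined, and let $v_0$ be the place of $F$ that it induces. The constants $c,c_1,c_2,\dots$ depend only on these data.

\subsection{The construction of sections that are small along an analytic subgroup}

Extend $\Theta$ to $\cA$, and let $\theta$ generate it near the origin of $\cA_k$.

\begin{proposition}\label{count}
There are an open subgroup $G_0\subset\cG(\cO)$ and an $\cO$-lattice $\mathfrak g$ of invariant derivations with the following property. For all integers $D,R\geq1$, the group $H^0(\cG,\pi^*\Theta^D)$ has a subgroup of index at most
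$$\exp\big(c_1D^bR^{\,d-q-b+1}\big)$$
whose elements $f$ satisfy
$$|\partial_1\cdots\partial_j(f/\theta^D)(\gamma)|\leq|\varpi|^{R-j}$$
whenever $\gamma\in G_0$, $\partial_1,\dots,\partial_j\in\mathfrak g$, and $\Xi$ vanishes on $\log\gamma$ and on the $\partial_i$.
\end{proposition}

\begin{proof}
Let $\cG'$ be the dilatation of $B$ on $\cG$, obtained locally by adjoining $u/\varpi$ for all $u$ in the ideal of $B$ (\cite{BLR}, \S3.2). It is a smooth commutative group scheme over $\cO$ with generic fibre $G$, and $\cG'_k\to B$ is a surjective homomorphism whose fibres are affine spaces. The kernel is therefore unipotent. So the image $B'$ of multiplication by a large power of $p$ on $\cG'_k$ is an abelian variety, and $B'\to B$ is an isogeny. We take $G_0$ to be the kernel of $\cG'(\cO)\to\cG'(k)$, and $\mathfrak g=\Lie\cG'$.

Let $\fG$ be the $\varpi$-adic completion of $\cG'$. Its generic fibre is the closed tube of $B$, which is quasi-compact and geometrically connected. So $\Xi$ has a basis $d\lambda_1,\dots,d\lambda_q$ with $\lambda_i\in H^0(\fG,\cO_\fG)$ and $\lambda_i(0)=0$. Let $J$ be the ideal sheaf of functions $u$ such that $\varpi^nu\in(\lambda_1,\dots,\lambda_q)$ for some $n$. Let $I$ be the ideal sheaf of $B'$ in $\fG$, which contains $\varpi$. The subgroup we want is the kernel of
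\begin{equation}\label{restriction}
H^0(\cG,\pi^*\Theta^D)\to H^0\big(\fG,\pi^*\Theta^D\otimes\cO_\fG/(J+I^R)\big).
\end{equation}
Indeed, each $\partial_i$ kills the $\lambda$'s, so it preserves $J$, and it maps $I^n$ into $I^{n-1}$. On $G_0$ we have $\lambda_i=(d\lambda_i)\circ\log$, so $J$ vanishes at $\gamma$. The values of $I$ at $\gamma$ lie in $\varpi\cO$. This gives the stated inequality, and it remains to bound the order of the target of (\ref{restriction}).

The conormal bundle of $B'$ in $\cG'_k$ has a basis of translation-invariant sections. Lift them locally to $y_1,\dots,y_{d-b}\in I$. Then $\varpi,y_1,\dots,y_{d-b}$ is a regular sequence generating $I$, and each $y_i$ is well defined modulo $(\varpi)+I^2$. Order the monomials in $\varpi,y_1,\dots,y_{d-b}$ first by total degree, then by the exponent of $\varpi$, and then lexicographically. For a monomial $\mu$, let $I_{\geq\mu}$ and $I_{>\mu}$ be the ideals generated by the monomials that are at least $\mu$ and greater than $\mu$, respectively.

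Changing the lifts $y_i$ changes $\mu$ by an element of $I_{>\mu}$. So these ideals are globally defined, and $I_{\geq\mu}/I_{>\mu}\cong\cO_{B'}$, with generator $\mu$. Hence $\cO_\fG/(J+I^R)$ has a filtration with quotients
$$(I_{\geq\mu}+J)/(I_{>\mu}+J)\cong\cO_{Z_\mu},\qquad\deg\mu<R,$$
for certain closed subschemes $Z_\mu$ of $B'$.

We claim that each $Z_\mu$ is either empty or all of $B'$. A point $a\in B'(\bar k)$ of order $n$ prime to $p$ lifts to a point $\tilde a$ of order $n$ of $\cG'$, over an unramified extension of $\cO$. Translation by $\tilde a$ preserves $I_{\geq\mu}$ and $I_{>\mu}$. It changes $\lambda_i$ by a constant, since $d\lambda_i$ is invariant, and this constant is killed by $n$. So it fixes the $\lambda_i$ and preserves $J$. Thus $Z_\mu$ is stable under a Zariski dense set of translations of the reduced scheme $B'$, which proves the claim.

The number of $\mu$ of degree less than $R$ with $Z_\mu=B'$ is now the length of $\cO_\fG/(J+I^R)$ at the generic point of $B'$. The formal subscheme defined by $J$ is flat over $\cO$. Its generic fibre is smooth of dimension $d-q$, since the $d\lambda_i$ are everywhere independent, so its special fibre has dimension $d-q$ as well. Its local ring at the generic point of $B'$ therefore has dimension at most $d-q-b+1$, and has maximal ideal generated by $I$. By the Hilbert--Samuel theorem, the length in question is $O(R^{d-q-b+1})$.

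Finally, $B'\to\cA_k$ is finite, so $\Theta$ pulls back to an ample bundle on $B'$, and $\dim_kH^0(B',\pi^*\Theta^D)=O(D^b)$. Multiplying the last two bounds completes the proof.
\end{proof}

\subsection{The construction of a basis of small height}

Identify the character group of $T$ with $\Z^{\dim T}$, with the sup norm $|l|$. Then $\pi_*\cO_G=\bigoplus_l\cP_l$, where $l\mapsto\cP_l\in\operatorname{Pic}^0(A)$ is a homomorphism. For positive integers $D$ and $D'$, put
$$\cW(D,D')=\bigoplus_{|l|\leq D'}H^0(A_F,\Theta^D\otimes\cP_l)\subset H^0(G_F,\pi^*\Theta^D).$$
The space $\cW(1,1)$ embeds $G$ in a projective space. Since $\Theta$ is a fourth power, a theorem of Mumford (\cite{Mu}, Theorem 9) says that
$$H^0(\Theta\otimes\cP_l)\otimes H^0(\Theta^n\otimes\cP_{l'})\to H^0(\Theta^{n+1}\otimes\cP_{l+l'})$$
is surjective for all $n\geq1$. So $\cW(M,M)$ consists of the homogeneous polynomials of degree $M$ in the elements of $\cW(1,1)$.

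At each place $v$ of $F$, we give the line bundles on $A$ their canonical metrics $\|\cdot\|_v$ (\cite{BoG}, \S9.5). These are compatible with tensor products and with pullback by homomorphisms, and at places of good reduction they come from the smooth model.

\begin{lemma}\label{basis}
Let $D,N\geq1$ and $M=DN^2$. Then $\cW(D,DN)$ has dimension at least $M^dN^{-w}$. It has an $F$-basis each of whose members lies in one summand, and has sup norm at most $1$ at the finite places and at most $\exp(c_2M)$ at the infinite ones.
\end{lemma}

\begin{proof}
The dimension is at least $(DN)^{\dim T}D^{\dim A}=M^dN^{-w}$. Fix bases of the summands of $\cW(1,1)$, scaled to have sup norm at most $1$ at all finite places. For $|l|\leq DN$ we have an isometry
$$[N]^*(\Theta^D\otimes\cP_l)\cong\Theta^M\otimes\cP_{Nl},$$
and $|Nl|\leq M$. So the sections of this bundle are spanned by monomials of degree $M$ in the fixed bases. The trace along $[N]:A\to A$ maps these sections onto $H^0(\Theta^D\otimes\cP_l)$. It does not increase sup norms at finite places, and multiplies them by at most $N^{2\dim A}$ at infinite places. We can therefore pick a basis among the traces of the monomials.
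\end{proof}

\subsection{The construction of the auxiliary function}

We will use the zero estimate of Philippon (\cite{Ph}, Th\'eor\`eme 2.1) in the following form.

\begin{lemma}[Philippon]\label{zero}
There is a constant $c\geq1$, depending only on $G$ and its projective embedding, with the following property. Let $\Sigma\subset G(\Qb)$ be a finite set containing $0$. Suppose that a homogeneous polynomial of degree $M$ is not identically zero on $G$, but vanishes to order greater than $dM$ along $W$ at every sum of $d$ elements of $\Sigma$. Then there is a connected algebraic subgroup $H\neq G$ such that
$$M^{\dim\,(W+\Lie H)/\Lie H}\cdot\#\big((\Sigma+H)/H\big)\leq c\,M^{\dim G/H}.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the conclusion fails. Then there is a real number $\kappa$ with
$$\max\Big(2,\frac{w-2b}{q}\Big)<\kappa<\frac me.$$
Passing to a subgroup of finite index, we may assume that $\Gamma$ is free and contained in $G_0$. Let $\Gamma(N)$ be the set of combinations of a fixed basis of $\Gamma$ with integer coefficients between $0$ and $N$. Choose an $F$-basis of $W$ inside $\mathfrak g$, and let $\partial^\tau$ denote the monomial in this basis with multi-exponent $\tau$.

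Fix $\epsilon>0$ so small that $\kappa(q-\epsilon(d+1))>w-2b$. For a large integer $N$, put
$$D=\lceil N^{\kappa-2}\rceil,\qquad M=DN^2,\qquad R=\lceil M^{1+\epsilon}\rceil,$$
so that $N^\kappa\leq M\leq2N^\kappa$.

Consider the combinations of the basis in Lemma \ref{basis} with integer coefficients between $0$ and $\exp(M)$. They lie in $H^0(\cG,\pi^*\Theta^D)$, and the logarithm of their number is at least $M^{d+1}N^{-w}$. The logarithm of the index in Proposition \ref{count} is
$$O\big(M^{d-q+1+\epsilon(d+1)}N^{-2b}\big),$$
which is smaller when $N$ is large. Taking a difference, we get a non-zero $f\in\cW(D,DN)$ that lies in the subgroup of Proposition \ref{count}, and has integer coefficients of size at most $\exp(M)$.

We claim that $f$ vanishes to order greater than $dM$ along $W$ at every $\gamma\in\Gamma(dN)$. If not, choose $\gamma$, and then $\tau$ of least total order $|\tau|\leq dM$, such that
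$$\eta=\partial^\tau(f/u^D)(\gamma)\cdot u(\pi\gamma)^D\neq0,$$
where $u$ is a local generator of $\Theta$ at $\pi\gamma$. By the minimality of $|\tau|$, the element $\eta$ of the fibre of $\Theta^D$ at $\pi\gamma$ is independent of $u$. It is defined over $F$, and we estimate it at each place.

Let $S$ be a finite set of places, containing $v_0$ and the infinite ones, outside of which $G$ has good reduction and the points of $\Gamma$ and the basis of $W$ are integral. For $v\notin S$ we have $\|\eta\|_v\leq1$.

Now let $v\in S$. A point $\gamma'$ of $G$ defines a non-zero linear form on the fibre of $\cP_l$ at $\pi\gamma'$. The logarithm of its norm is continuous in $\gamma'$, and is additive in both $l$ and $\gamma'$ by the compatibilities of the canonical metrics. So it is $O(DN\cdot N)=O(M)$ when $|l|\leq DN$ and $\gamma'=\gamma+\exp z$, with $z$ in a fixed small polydisc. By Lemma \ref{basis}, $\|f\|_v\leq\exp(c_3M)$ at these points.

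Since $A(F_v)$ is compact, we can shrink the polydisc, independently of $\gamma$, so that $\Theta$ has a generator $u$ with $c_4^{-1}\leq\|u\|_v\leq c_4$ at all the points $\pi(\gamma+\exp z)$. Cauchy's inequality for $f/u^D$ then gives
$$\log\|\eta\|_v\leq c_5M\log M.$$

The weighted sum of the $\log\|\eta\|_v$ over all places is $-D\hat h(\pi\gamma)$, where $\hat h$ is the N\'eron--Tate height of $\Theta$. This is at least $-c_6DN^2=-c_6M$. Therefore
$$\log\|\eta\|_{v_0}\geq-c_7M\log M.$$
But Proposition \ref{count} gives $\|\eta\|_{v_0}\leq|\varpi|^{R-dM}$. This is impossible for large $N$, and the claim follows.

The pullback $[N]^*f$ is a non-zero element of $\cW(M,M)$, so it is a homogeneous polynomial of degree $M$. By the claim, we can apply Lemma \ref{zero} to it with $\Sigma=[N]^{-1}\Gamma(N)$. Let $H$ be the resulting subgroup. As $H$ is connected, $G[N]$ maps onto $(G/H)[N]$, so
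$$\#\big((\Sigma+H)/H\big)\geq N^{m(H)}.$$
Also $\dim\,(W+\Lie H)/\Lie H=\dim G/H-e(H)$. Hence
$$N^{m(H)}\leq c\,M^{e(H)}\leq2^dc\,N^{\kappa e(H)}.$$
If $e(H)=0$, then $m(H)-\kappa e(H)\geq1$ because $H\neq G$. Otherwise $m(H)-\kappa e(H)\geq m/e-\kappa>0$ by hypothesis. In both cases we have a contradiction for large $N$.
\end{proof}

\section{Frobenius and specializations.}

From now on, all semi-abelian varieties have good ordinary reduction.

\begin{lemma}\label{unitroot}
Let $\phi$ be the Frobenius endomorphism of $B_G$ over $k$, and let $n=\dim B_G$. Let $\Pi(X)=\sum_{j=0}^na_jX^j$ be the monic polynomial whose roots are the $n$ eigenvalues of $\phi$ that are $p$-adic units. If a form $\xi$ vanishes on $U_G$, then $\Pi(\phi^*)[\xi]=0$ in $H^1(B_G)$.
\end{lemma}

\begin{proof}
Note that $\Pi\in\Z_p[X]$. The endomorphism $\phi$ lifts to $\cB_G$, and acts on the invariant forms of $\cB_G$ by a matrix that vanishes modulo $\varpi$. So $\Pi$ is its characteristic polynomial on the quotient of $H^1(B_G)$ by these forms. Hence $\Pi(\phi^*)[\xi]$ is the class of an invariant form $\omega_1$ on $\cB_G$, and we must show that $\omega_1=0$.

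Embed $B_G$ in the special fibre of $\cB_G\times\cG^{n+1}$ by $x\mapsto(x;x,\phi x,\dots,\phi^nx)$. Let $\xi_0,\dots,\xi_n$ be the copies of $\xi$ on the factors of $G^{n+1}$. By functoriality, $\omega_1-\sum a_j\xi_j$ is null on the image of $B_G$. Its primitive is bounded on the closed tube.

The homomorphism $x\mapsto(x;\iota x,\iota\phi x,\dots,\iota\phi^nx)$ on $\hat\cB_G$ agrees with this embedding modulo $\varpi$. So it maps the whole kernel of reduction of $\cB_G$ into the closed tube. It pulls our form back to $\omega_1$, because $\iota^*\xi=0$. Thus the homomorphism $\omega_1\circ\log$ is bounded on the kernel of reduction of $\cB_G(\overline\Z_p)$. That group is $p$-divisible, so the homomorphism is zero, and $\omega_1=0$.
\end{proof}

Let $L\subset\Qb$ be a number field of degree $\ell\geq3$, with integers $\cO_L$. We always take $L$ to contain the Frobenius eigenvalues of the reduction of $A$. It then also contains those of any quotient of a power of $A$, over any large enough finite field.

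For a semi-abelian variety $G_1$, we let $G_1\otimes\cO_L$ be $G_1^\ell$ with the action of $\cO_L$ given by a $\Z$-basis. If $\cO_L$ acts on $G$, we call a form $\xi$ an \emph{eigenform} if $a^*\xi=a\xi$ for all $a\in\cO_L$. The rule $\xi(v\otimes a)=a\xi(v)$ identifies the forms on $G_1$ with the eigenforms on $G_1\otimes\cO_L$.

\begin{lemma}\label{half}
Suppose that $\cO_L$ acts on $G$, that $L$ contains the Frobenius eigenvalues of $B_G$, and that there is a surjective $\cO_L$-linear homomorphism $G\to A_1\otimes\cO_L$, where $A_1$ is an abelian variety. Then there is an abelian subvariety $B\subset\cG_k$ with $2\dim B\geq\ell\dim A_1$, on which every eigenform that vanishes on $U_G$ is null.
\end{lemma}

\begin{proof}
The coefficients $a_j$ of $\Pi$ lie in $\cO_L$, so $\psi=\sum a_j\phi^j$ is an endomorphism of $B_G$. Let $B$ be its image. For an eigenform $\xi$ vanishing on $U_G$, Lemma \ref{unitroot} gives $\psi^*[\xi]=\Pi(\phi^*)[\xi]=0$. A surjection of abelian varieties is injective on $H^1$, so $\xi$ is null on $B$.

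Now $B$ maps onto the image of $\psi$ on the reduction of $A_1\otimes\cO_L$. We compute the rank of $\psi$ on a Tate module of this reduction, at a prime other than $p$. After extending scalars, the module is a sum of copies of the Tate module of $A_1$, one for each embedding $\nu$ of $L$, and $\psi$ acts on the copy indexed by $\nu$ as $\Pi^\nu(\phi)$.

Exactly $\dim A_1$ of the $2\dim A_1$ eigenvalues of $\phi$ on $A_1$ are roots of $\Pi$, namely the units. The same count holds for each $\Pi^\nu$, because the characteristic polynomial of $\phi$ has rational coefficients. Since $\phi$ is semisimple, $\psi$ has rank $\ell\dim A_1$.
\end{proof}

We apply this to the following groups. Up to isogeny, the $\cO_L$-linear extensions of $A\otimes\cO_L$ by $\Gm\otimes\cO_L$ are classified by $A^\vee(\Qb)\otimes L$. Explicitly, for $x=\sum Q_i\otimes a_i$ with $a_i\in\cO_L$, the extension $G_x$ is the pushout of
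$$(G_{Q_1}\times_A\dots\times_AG_{Q_r})\otimes\cO_L$$
along the map $(a_1,\dots,a_r):\Gm^r\otimes\cO_L\to\Gm\otimes\cO_L$.

Let $\xi_x$ be the form on $G_x$ that vanishes on $U_{G_x}$ and restricts to the eigenform $dz/z$ on the torus. It is an eigenform, and its pullback to the group displayed above is $\sum a_i\xi_{Q_i}$. So for $\tilde y\in G_x(\Qb)$ lying above $y\in A(\Qb)\otimes\cO_L$,
\begin{equation}\label{value}
\xi_x(\log\tilde y)\equiv\delta(y,x)\pmod\cL.
\end{equation}
By changing $\tilde y$, we can add any $\cO_L$-linear combination of logarithms of algebraic numbers to the left side. By multiplying $\tilde y$ by rational powers of $p$ in the torus, we can make it integral without changing its logarithm.

\begin{proof}[Proof of Theorem \ref{generalzeta}]
Suppose that $\sum a_i\xi_{Q_i}$ is algebraic, with the $a_i$ not all zero. Restricting to the torus shows that the $a_i$ are algebraic, so we may assume that they lie in $\cO_L$. Put $x=\sum Q_i\otimes a_i$. Then $\xi_x$ is algebraic.

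Let $H$ be the largest connected algebraic subgroup of $G_x$ on which $\xi_x$ vanishes. It is stable under $\cO_L$. It meets $\Gm\otimes\cO_L$ in a finite group, because this torus has no proper non-trivial $\cO_L$-stable subtorus, and $\xi_x$ does not vanish on it. So $G_x$ splits up to isogeny over $\pi(H)$.

Let $\cO_L^*$ be the $\Z$-dual of $\cO_L$, which is the character group of the torus. The splitting means that for each $\chi\in\cO_L^*$, the point
$$\sum_iQ_i\otimes a_i\chi\in A^\vee\otimes\cO_L^*=(A\otimes\cO_L)^\vee$$
has torsion image in $\pi(H)^\vee$. By the density hypothesis, each $C\otimes a_i\chi$ has trivial image there, and hence so does $C\otimes\cO_L^*$. Dually, the surjection $A\otimes\cO_L\to C^\vee\otimes\cO_L$ kills $\pi(H)$.

Put $G=G_x/H$. The form $\xi_x$ descends to $G$ and vanishes on $U_G$. By Lemma \ref{half} with $A_1=C^\vee$, it is null on some $B\neq0$. We apply Theorem \ref{main} with $\Gamma=0$, and with $\Omega$ and $\Xi$ spanned by $\xi_x$. Here $e=1$ and $m=w(G)\geq\ell>2$, and the maximality of $H$ gives $e(H')=0$ for every connected $H'\neq0$. We get $w(G)\leq w(G)-2\dim B$, a contradiction.

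For the last assertion, note that some multiple $nQ$ generates a dense subgroup of a non-zero abelian subvariety, and that $G_Q$ is isogenous to $G_{nQ}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeta}]
The multiples of $(Q_1,\dots,Q_r)$ are dense in $E^r$. If $\sum a_i\zeta(Q_i)$ is algebraic for some $a_i\in\Qb$, then $\sum a_i\xi_{Q_i}$ is algebraic by Lemma \ref{dictionary}(a). So all the $a_i$ vanish by Theorem \ref{generalzeta}.
\end{proof}

For the rest of this section, assume that $\End(A)=\Z$. To prove Theorem \ref{generalsigma} we will need to work on powers of $A$. Put $V=A(\Qb)\otimes\Qb$ and $V'=A^\vee(\Qb)\otimes\Qb$. The pairing $\delta$ for $A^n$ is the sum of the pairings on the $n$ coordinates. A linear surjection $u:\Qb^n\to\Qb^{n'}$ induces maps $u:V^n\to V^{n'}$ and $u^t:V'^{\,n'}\to V'^{\,n}$, which are adjoint for $\delta$. For finite-dimensional subspaces $Y\subset V^n$ and $X\subset V'^{\,n}$, and for $n'\geq1$, we set
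$$X_u=(u^t)^{-1}X,\qquad\mu(u)=\frac{\dim u(Y)+gn'}{\dim X_u+gn'}.$$

\begin{proposition}\label{powers}
Let $y_1,\dots,y_r$ and $x_1,\dots,x_s$ be bases of $Y$ and $X$, and suppose that $\mu(u)\geq\mu(\mathrm{id})$ for all $u$. If a matrix $(h_{ij})$ over $\Qpb$ of rank $\rho$ is congruent to $(\delta(y_i,x_j))$ modulo $\cL$, then
$$rs\leq(gn)^2+\rho\,(r+s+2gn).$$
\end{proposition}

\begin{proof}
We may assume that $\rho<s$. After enlarging $L$ and multiplying the $x_j$ and $y_i$ by integers, all the coefficients involved lie in $\cO_L$. Let $G$ be the fibre product of the $G_{x_j}$ over $A^n\otimes\cO_L$. By (\ref{value}) and the remarks after it, there are integral algebraic points $\tilde y_i$ of $G$ above the $y_i$ with
$$\xi_{x_j}(\log\tilde y_i)=h_{ij}.$$

Let $\Gamma$ be the $\cO_L$-module generated by the $\tilde y_i$, and let $\Omega$ be the space of algebraic eigenforms on $G$. Let $\Xi$ be the space of combinations of the $\xi_{x_j}$ that vanish on the $\log\tilde y_i$, and hence on $\log\Gamma$. Let $B$ be given by Lemma \ref{half} with $A_1=A^n$. In the notation of Theorem \ref{main},
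$$m=\ell(r+s+2gn),\qquad e=s+gn,\qquad\dim\Xi=s-\rho,\qquad w(G)-2\dim B\leq\ell(s+gn).$$
In particular, $m/e=\ell(1+\mu(\mathrm{id}))>2$.

We must check that $m(H)\geq(m/e)e(H)$. Replacing $H$ by the group generated by its images under $\cO_L$ does not change $e(H)$, and does not increase $m(H)$. So we may assume that $H$ is $\cO_L$-stable.

Since $\End(A)=\Z$, the map from $A^n\otimes\cO_L$ onto the abelian quotient of $G/H$ is given up to isogeny by a linear surjection $u:L^n\to L^{n'}$. Likewise the map on tori is given by a linear surjection $L^s\to L^{s'}$. The pushout of $G$ along the second map is isogenous to the pullback of $G/H$ along the first. So $s'$ independent combinations of the $x_j$ lie in the image of $u^t$.

If $n'=0$, this forces $s'=0$ and $H=G$, and there is nothing to check. Otherwise it gives $s'\leq\dim X_u$. We also have $e(H)=s'+gn'$ and $m(H)\geq\ell(\dim u(Y)+s'+2gn')$. Hence
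$$m(H)/e(H)\geq\ell(1+\mu(u))\geq m/e,$$
as needed. Theorem \ref{main} now yields
$$(r+s+2gn)(s-\rho)\leq(s+gn)^2,$$
which is the stated inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generalsigma}]
Part (a) is the case $n=1$ of Proposition \ref{powers}, in which the condition on $\mu$ is automatic.

For (b), let $\Delta$ be the dimension of the span of the $\delta(P_i,Q_j)$. We take $n=r$, and let $Y\subset V^r$ consist of the vectors
$$y_f=(f(1)P_1,f(2)P_2,\dots,f(r)P_r),$$
where $f$ runs over the polynomials over $\Qb$ of degree less than $2g^2$. Since $r\geq2g^2$, we have $\dim Y=2g^2$.

If $u$ is a surjection onto $\Qb^{n'}$, then at least $n'$ of the standard basis vectors of $\Qb^r$ have non-zero image. As the $P_i$ are independent, $u(y_f)=0$ forces $f(i)=0$ at each of the corresponding indices $i$. So
\begin{equation}\label{balanced}
\dim u(Y)\geq\min(2g^2,n')\geq\frac{n'}{r}\dim Y.
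\end{equation}

Let $X$ be the space of vectors in $V'^{\,r}$ that are orthogonal to $Y$ and have all their coordinates in the span of the $Q_j$. Each member of a basis of $Y$ imposes at most $\Delta$ linear conditions on such a vector, so
\begin{equation}\label{large}
\dim X\geq r^2-2g^2\Delta.
\end{equation}

The function $\mu$ takes finitely many values, and we choose $u$ to minimize it. The pair $(u(Y),X_u)$ satisfies the hypotheses of Proposition \ref{powers} with $\rho=0$. So $\dim u(Y)\cdot\dim X_u\leq(gn')^2$, or equivalently $\dim u(Y)/(gn')\leq\mu(u)$. With (\ref{balanced}), this gives
$$\frac{\dim Y}{gr}\leq\frac{\dim u(Y)}{gn'}\leq\mu(u)\leq\mu(\mathrm{id})=\frac{\dim Y+gr}{\dim X+gr}.$$
Hence $\dim Y\cdot\dim X\leq g^2r^2$, that is, $\dim X\leq r^2/2$. Comparing with (\ref{large}), we get $\Delta\geq r^2/(4g^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sigma}]
By Lemma \ref{dictionary}(b), the listed numbers have the same span in $\Qpb/\cL$ as the $\delta(P_i,P_j)$. So the result is Theorem \ref{generalsigma}(b) with $g=1$ and $Q_j=P_j$.
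\end{proof}

\section{Recovering $p$-adic heights.}

Let $A$ be an abelian variety over $\Q$ with good ordinary reduction at $p$. Let
$$\langle\ ,\ \rangle:A(\Q)\times A^\vee(\Q)\to\Q_p$$
be the canonical height pairing \cite{MT1}, \cite{Sc} attached to the idele class character whose component at $p$ is $\log_p$.

\begin{corollary}\label{heights}
Suppose that $A$ has dimension $g$ and rank $r$, and that $\End(A_{\Qb})=\Z$.

a) If $r\geq2g^2$, the values of the pairing span a $\Qb$-space of dimension at least $r^2/(4g^2)$, even modulo $\cL$. In particular, on a non-CM elliptic curve of rank at least $3$, there are two values whose quotient is transcendental.

b) If subgroups of $A(\Q)$ and $A^\vee(\Q)$ of ranks $r_1$ and $r_2$ are orthogonal, then $r_1r_2\leq g^2$. In particular, if $r>g^2$, then only torsion points of $A(\Q)$ are orthogonal to all of $A^\vee(\Q)$.

c) The $\Q_p$-bilinear extension of the pairing has rank at least $(r-g)/2$.
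\end{corollary}

\begin{proof}
In the construction of \cite{MT1}, $\langle P,Q\rangle$ is a finite sum of local terms evaluated at a point $\tilde P\in G_Q(\Q)$ above $P$. The term at a prime $l\neq p$ is a rational multiple of $\log_pl$. The term at $p$ is a homomorphism on $G_Q(\Q_p)$ that extends $\log_p$.

When $Q$ reduces to $0$, this homomorphism vanishes on the splitting given by the unique trivialization of the formal Poincar\'e biextension. That splitting reduces to the obvious one, so by (\ref{criterion}) the term at $p$ is $\xi_Q(\log\tilde P)$. By bilinearity, $\langle P,Q\rangle\equiv\delta(P,Q)$ modulo $\cL$ for all $P$ and $Q$.

Part (a) is now Theorem \ref{generalsigma}(b). Parts (b) and (c) are the cases $\rho=0$ and $r=s$ of Theorem \ref{generalsigma}(a).
\end{proof}

\begin{remark}\label{boundary}
For an elliptic curve of rank one whose height pairing vanished, Theorem \ref{generalsigma}(a) would read $1\leq1$. So Schneider's conjecture in rank one stands to this theorem as the four exponentials problem stands to the six exponentials theorem, and our argument does not decide it.

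On the other hand, the subvariety $B$ is essential to what we do prove. With $B=0$ and $\rho=0$, the proof of Proposition \ref{powers} gives only $(r-gn)s\leq2(gn)^2$. This says nothing when $\dim Y\leq gn$, which is the range used for Theorem \ref{sigma}.
\end{remark}

\begin{thebibliography}{MTT}

\bibitem[AKS]{AKS} T. Adachi, Y. Katagiri, R. Shii, \textit{A difference formula of $p$-adic height pairings via the Bloch--Kato logarithm map}, arXiv:2609.35626.

\bibitem[Be]{Be} P. Berthelot, \textit{Finitude et puret\'e cohomologique en cohomologie rigide}, Invent. Math. 128 (1997), 329--377.

\bibitem[Ber]{Ber} D. Bertrand, \textit{Valeurs de fonctions th\^eta et hauteurs $p$-adiques}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. 22, Birkh\"auser, 1982, 1--11.

\bibitem[Bi]{Bi} F. Bianchi, \textit{$p$-Adic sigma functions and heights on Jacobians of genus $2$ curves}, arXiv:2302.03454.

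\bibitem[Bl]{Bl} C. Blakestad, \textit{On Generalizations of $p$-Adic Weierstrass Sigma and Zeta Functions}, PhD thesis, University of Colorado Boulder, 2018.

\bibitem[BG]{BG} C. Blakestad, D. Grant, \textit{On the universal $p$-adic sigma and Weierstrass zeta functions}, arXiv:1903.02480.

\bibitem[BoG]{BoG} E. Bombieri, W. Gubler, \textit{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \textit{N\'eron Models}, Springer-Verlag, 1990.

\bibitem[Bo]{Bo} J.-B. Bost, \textit{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001), 161--221.

\bibitem[BD]{BD} A. Burungale, D. Disegni, \textit{On the non-vanishing of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, arXiv:1803.09268.

\bibitem[Ha]{Ha} R. Hartshorne, \textit{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968), 403--450.

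\bibitem[Ka]{Ka} N. Katz, \textit{Crystalline cohomology, Dieudonn\'e modules, and Jacobi sums}, in Automorphic Forms, Representation Theory and Arithmetic (Bombay, 1979), Springer-Verlag, 1981, 165--246.

\bibitem[MST]{MST} B. Mazur, W. Stein, J. Tate, \textit{Computation of $p$-adic heights and log convergence}, Documenta Math., Extra Volume (2006), 577--614.

\bibitem[MT1]{MT1} B. Mazur, J. Tate, \textit{Canonical height pairings via biextensions}, in Arithmetic and Geometry I, Progr. Math. 35, Birkh\"auser, 1983, 195--237.

\bibitem[MT2]{MT2} B. Mazur, J. Tate, \textit{The $p$-adic sigma function}, Duke Math. J. 62 (1991), 663--688.

\bibitem[MTT]{MTT} B. Mazur, J. Tate, J. Teitelbaum, \textit{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986), 1--48.

\bibitem[Mu]{Mu} D. Mumford, \textit{Varieties defined by quadratic equations}, in Questions on Algebraic Varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.

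\bibitem[Ph]{Ph} P. Philippon, \textit{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383; errata and addenda, 115 (1987), 397--398.

\bibitem[Ro]{Ro} D. Roy, \textit{Matrices whose coefficients are linear forms in logarithms}, J. Number Theory 41 (1992), 22--47.

\bibitem[Sc]{Sc} P. Schneider, \textit{$p$-adic height pairings I}, Invent. Math. 69 (1982), 401--409.

\bibitem[Wa]{Wa} M. Waldschmidt, \textit{On the transcendence method of Gel'fond and Schneider in several variables}, in New Advances in Transcendence Theory, Cambridge University Press, 1988, 375--398.

\bibitem[Wu]{Wu} G. W\"ustholz, \textit{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. 129 (1989), 501--517.

\end{thebibliography}
\end{document}
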